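\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\xhdr}[1]{\paragraph{\bf #1}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\smallskip}
\newenvironment{proof}{\noindent{\bf Proof:~~}}{\qed}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:~~}}{\qed}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{On Discrete Preferences and Local Search:\\ A Dichotomy for All Finite-Valued Constraint Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a discrete preference game, players on a network choose points of a finite metric space, trading off a private preference against agreement with their neighbors. The pure equilibria are the local minima of a weighted sum of cost functions of a few fixed types. Local optima of Max-Cut, Max-SAT, multiway cut and every other finite-valued constraint satisfaction problem have the same form.

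Thapper and \v{Z}ivn\'y determined, for every set of cost types, whether a \emph{global} optimum can be found efficiently. For \emph{local} optima, such a classification was known only for Boolean relations.

We give the classification over every finite domain. For each finite set of rational-valued cost functions and each fixed $k$, finding an assignment that cannot be improved by changing $k$ variables is either solvable in polynomial time or PLS-complete. It is solvable in polynomial time if some subset of the domain is closed under $k$-variable best responses and can be optimized globally by linear programming, and it is PLS-complete in every other case. Once $k$ reaches the domain size minus one, the local and global problems have the same tractable cases, and this threshold is sharp. For weighted discrete preference games, the tractable metrics are the orientable modular ones, and these are also exactly the metrics for which every directed network has a pure equilibrium.
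\end{abstract}

\section{Introduction}

When the members of a network revise their choices one at a time, each lowering her own cost, the process can stop only at an equilibrium. Whether such a state can be found efficiently, by the players or by anyone else, is a basic test of equilibrium as a prediction. The answer depends on the type of interaction between neighbors, and our goal is to describe this dependence exactly.

\xhdr{Discrete Preferences and Local Optima}
Chierichetti, Kleinberg and Oren \cite{CKO} introduced games in which strategies are points of a finite metric space, and a player pays for her distance from a preferred point and from her neighbors. They studied how the geometry of the space affects equilibria, and found tree metrics to be especially well behaved. Lolakapuri et al.\ \cite{LBNPD} took up the computational question. In weighted networks, they found equilibria in polynomial time for trees and for products of paths, and proved PLS-completeness for a particular metric on twelve points. Ishizuka and Kamiyama \cite{IK} asked what happens on other metrics. To our knowledge, the weighted case was open even for three equidistant points.

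These games have an exact potential, so their equilibria are the local minima of a weighted sum of terms of a few fixed types. Stable states of spin systems, and locally optimal cuts, labelings and truth assignments, fit the same description. The question about metrics is therefore part of a larger one, raised by Johnson, Papadimitriou and Yannakakis when they defined the class PLS \cite{JPY}: when is it easy to find a local optimum?

\xhdr{Local and Global Optimization}
For global optimization the answer is known. Every finite-valued constraint language is either solved by a linear program or NP-hard \cite{KTZ,TZ}. For the languages that come from metrics, Karzanov and Hirai identified the boundary geometrically \cite{Kar98,Kar04,Hirai}.

Local optimization is less well understood. Krentel \cite{Kre} and Sch\"affer and Yannakakis \cite{SY} proved that basic problems such as Max-Cut are PLS-complete. Later work restricted degrees, arities and constraint graphs \cite{ET,DM,KCJ,HHH}. The only classification by constraint type that we know of is due to Chapdelaine and Creignou \cite{CC}, and covers relations on a two-element domain.

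The global theory does not carry over, for two reasons. First, its hardness proofs use gadgets whose auxiliary variables take their best joint values. At a local optimum those variables may be stuck elsewhere. Second, the two boundaries really differ: there are NP-hard languages whose local optima are trivial to find.

\xhdr{Formalizing the Question}
A \emph{language} $\Gamma$ is a finite set of functions $f:D^r\to\mathbb{Q}$, of any arities, on a finite domain $D$. An \emph{instance} is a function
$$\Phi(z)=\sum_t w_t\, f_t\big(z_{i(t,1)},\dots,z_{i(t,r_t)}\big),\qquad z\in D^n,$$
where $f_t\in\Gamma$ and the weights $w_t\ge0$ are rationals written in binary. A variable may be repeated within a term. An assignment is a \emph{$k$-local optimum} if no change of at most $k$ variables lowers $\Phi$. We write $\LS_k(\Gamma)$ for the problem of finding one, by any algorithm. For fixed $\Gamma$ and $k$ this problem is in PLS. All costs are finite; we do not treat hard constraints.

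\xhdr{Overview of Results}
There is one natural way to solve $\LS_k(\Gamma)$. Find a set $S\subseteq D$ that no group of $k$ variables wants to leave when the others stay inside it, and optimize globally over $S$ by linear programming. Our main result, Theorem~\ref{thm:main}, says that $\LS_k(\Gamma)$ is PLS-complete whenever this method is unavailable. So there are no intermediate cases, and unless all of PLS is tractable there is no other source of tractability.

The proof has three parts. We first show that local search is hard for two-valued variables arranged in a ring of layers, where adjacent layers want to agree and the ring closes with a twist. The reduction uses a weak circuit to move disagreements along paths of equal weight, where they can travel at no cost.

We then prove a structure theorem. Either a twisted ring can be built from the cost functions directly, with no auxiliary variables, or the linear program is exact. This avoids the gadgets of the global theory. The proof is geometric, and works with maximal convex cones of cost functions. The first two parts assume that variables can be fixed to constants. The third removes this assumption by extracting the constants from an unknown local optimum.

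Finally, we return to discrete preference games. Equilibria can be computed in polynomial time for orientable modular metrics, and the problem is PLS-complete for all others, including three equidistant points. The same class of metrics governs the existence of equilibria in directed networks, which have no potential.

\section{Preliminaries}

We scale instances to take integer values whenever this is convenient. All our hardness results come from Local Max-Cut: given a graph with positive integer edge weights, find a cut that cannot be increased by moving one vertex. This problem is PLS-complete \cite{SY}.

For a nonempty $S\subseteq D$, an \emph{$S$-instance} is an instance whose terms may also have constants from $S$ as arguments.

\begin{definition}
A nonempty $S\subseteq D$ is \emph{$k$-closed} if every $S$-instance with at most $k$ variables, ranging over $D$, has a global minimizer with all its values in $S$.
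\end{definition}

\begin{definition}
A nonempty $S\subseteq D$ is \emph{LP-solvable} if there is a probability distribution on commutative operations $h:S^2\to S$ such that
\begin{equation}\label{eq:fpol}
\mathbb{E}\,f\big(h(x_1,y_1),\dots,h(x_r,y_r)\big)\le\tfrac12\big(f(x)+f(y)\big)
\qquad\text{for all } f\in\Gamma,\ x,y\in S^r .
\end{equation}
\end{definition}

Such a distribution is called a binary symmetric fractional polymorphism. Both definitions can be checked by finitely many linear programs. The name of the second comes from the following result.

\begin{theorem}[\cite{KTZ,TZ}]\label{thm:global}
The basic LP relaxation is exact for all instances over $S$ if and only if $S$ is LP-solvable. In that case a minimizer over $S^n$ can be found in polynomial time. Otherwise, minimizing over $S^n$ is NP-hard.
\end{theorem}

We can now state our main result.

\begin{theorem}\label{thm:main}
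Let $\Gamma$ be any language and let $k\ge1$. If some $k$-closed set is LP-solvable, then $\LS_k(\Gamma)$ is solvable in polynomial time. Otherwise $\LS_k(\Gamma)$ is PLS-complete.
\end{theorem}

The first statement is immediate. Minimize over $S^n$, where $S$ is $k$-closed and LP-solvable. Fixing all but $k$ variables leaves an $S$-instance, so no change of these variables helps. Sections~\ref{sec:ring}--\ref{sec:all} prove the second statement. Before that, we record when the local and global boundaries coincide.

\begin{corollary}
Suppose that $k\ge|D|-1$, or that each element of $D$ is the unique minimizer of some one-variable instance. Then $\LS_k(\Gamma)$ is solvable in polynomial time if $D$ is LP-solvable, and is PLS-complete otherwise.
\end{corollary}
\begin{proof}
The set $D$ is always $k$-closed, and under the second hypothesis no other set is. Suppose $k\ge|D|-1$ and $S$ is $k$-closed and LP-solvable. Any nonnegative weighting of the pairs $(f,x)$, with $x\in D^r$, defines an $S$-instance whose variables are the elements of $D\setminus S$. By closedness, some map $\pi:D\to S$ does at least as well on it as the identity. The minimax theorem gives a random $\pi$ with $\mathbb{E}f(\pi(x))\le f(x)$ for all $f$ and $x$. The operations $h(\pi(\cdot),\pi(\cdot))$ then show that $D$ is LP-solvable.
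\end{proof}

\begin{example}
The threshold $|D|-1$ is sharp. Let $D=\{0,\dots,r\}$ with $r\ge2$. Let $f(x_1,\dots,x_r)$ be $0$ on permutations of $1,\dots,r$, and $1$ elsewhere. Then $\{0\}$ is $(r-1)$-closed, so $\LS_{|D|-2}(\{f\})$ is trivial. But $D$ is not LP-solvable, since a commutative operation applied to $(1,2,3,\dots,r)$ and $(2,1,3,\dots,r)$ repeats a value.
\end{example}

\section{The Case of Two Values: Coordination on a Twisted Ring}\label{sec:ring}

Fix $m\ge1$. A \emph{ring instance of order $m$} has variables in $\{0,1\}$, called \emph{spins}. A \emph{literal} is a spin or its negation. Each literal has a \emph{phase} in $\mathbb{Z}_{2m}$, and negation adds $m$ to the phase. The objective is a sum of terms of two kinds:
\begin{itemize}
\item \emph{fields}, which are arbitrary rational functions of one spin;
\item \emph{bonds} $w\cdot[x\ne y]$, where $w>0$ and $x,y$ are literals of consecutive phases.
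\end{itemize}

An edge of a Max-Cut instance can be imitated by a path of $m$ bonds. The difficulty is that the violated bond of an uncut edge can lie anywhere on the path, out of reach of a vertex that would like to move. We steer it to that vertex with a circuit of very small weight. Enforcing a circuit through geometrically decreasing weights is a standard device \cite{Kre,SY}.

\begin{theorem}\label{thm:ring}
For every fixed $m$, finding a $1$-local optimum of a ring instance of order $m$ is PLS-hard.
\end{theorem}
\begin{proof}
Take an instance of Local Max-Cut with weights $w_e$. Give each vertex $v$ a spin $x_v$ of phase $0$. For each edge $e=(u,v)$, form a path of literals
$$x_u=y_{e,0},\ y_{e,1},\ \dots,\ y_{e,m-1},\ y_{e,m}=\neg x_v,$$
where each interior $y_{e,j}$ is a new spin of phase $j$. Join consecutive literals by \emph{path bonds} of weight $w_e$. The two ends of the path differ exactly when $e$ is uncut.

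Call a vertex \emph{selected} if it is the first one, in a fixed order, whose move increases the cut $x$. For $e=(u,v)$, define the \emph{target} $t_e(x)$ to be $y_{e,m}$ if $u$ is selected, and $y_{e,0}$ otherwise. Thus, for an edge at the selected vertex, the target is the value at the far end of its path.

The targets are computed from $x$ by a polynomial-size circuit of binary AND gates and negations. Make each gate a new spin, and express negations by literals. We also use copy gates, which have one input. A gate whose inputs have phase $j$ receives phase $j+1$, so at most $2m$ copy gates bring any literal to any phase. Insert copy gates so that the two inputs of each AND gate have the same phase, and so that each interior spin $y_{e,j}$ has a gate $t_{e,j}$ of phase $j-1$ computing $t_e$.

Number the gates $g_1,\dots,g_N$ in topological order. Add the cost
$$5^{-i}[g_i\ne a]\qquad\text{or}\qquad 5^{-i}\big([g_i\ne a]+[g_i\ne b]+g_i\big)$$
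according as $g_i$ copies $a$ or is the AND of $a$ and $b$. In both cases the correct value of $g_i$ is cheaper by at least $5^{-i}$. Finally, join each $t_{e,j}$ to $y_{e,j}$ by a \emph{control bond}. These bonds have positive weights, with total less than $5^{-N}/2$.

Consider any $1$-local optimum. Apart from its own terms, $g_i$ occurs in bonds of later gates, of total weight less than $2\sum_{i'>i}5^{-i'}\le 5^{-i}/2$, and in control bonds. So every gate is correct, and $t_{e,j}=t_e(x)$.

Next, every interior spin of $e$ equals $t_e$. One end of the path has value $t_e$. If the assertion fails, take the first interior spin, counting from that end, with the other value. Flipping it repairs one path bond, breaks at most one of the same weight, and repairs its control bond. It occurs in no other term, so this is an improvement.

Now suppose that some vertex $u$ is selected. On each of its paths, all literals other than the one at $u$ agree. Flipping $x_u$ therefore lowers the cost of the path bonds by exactly the gain in the cut, which is at least $1$. The gate bonds have total weight less than $1/2$, so the flip is an improvement. Hence no vertex is selected, and $x$ is a locally optimal cut.
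\end{proof}

\section{Richer Domains}\label{sec:rich}

Throughout this section we fix $S\subseteq D$ and let all variables range over $S$. Let $\LS^*(S)$ be the problem of finding a $1$-local optimum, over $S$, of an $S$-instance.

\subsection{Edges and Balanced Orientations}

Let $U=U(S)\subseteq\R^S$ be the convex cone generated by the one-variable $S$-instances and all constant functions. It contains every cost function that a single variable can face. Let $W$ be its linear span.

We say that $S$ is \emph{exposed} if every $a\in S$ is the unique minimizer of some member of $U$, and we assume this for the rest of the section. An \emph{edge} is an ordered pair $e=(a,b)$ of distinct elements such that some member of $U$ is minimized exactly on $\{a,b\}$. Its reverse is $\bar e=(b,a)$. Since $U$ has finitely many rational generators, the witnesses in these definitions can be taken to be instances.

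A \emph{section} is a function $g(x,y)$ obtained from some $f\in\Gamma$ by replacing each argument with $x$, with $y$, or with a constant from $S$. For ordered pairs $e=(a,b)$ and $e'=(a',b')$, put
$$\partial g(e,e')=g(a,a')+g(b,b')-g(a,b')-g(b,a').$$

\begin{definition}
$S$ is \emph{balanced} if we can choose one of $e,\bar e$ for every edge, called an \emph{arc}, so that $\partial g(e,e')\le0$ for all sections $g$ and all arcs $e,e'$.
\end{definition}

Graphs on pairs of values were used for global optimization in \cite{KZ,TZ}. In \cite{KZ} all unary functions are available, and in \cite{TZ} pairs are isolated by minimizing over auxiliary variables. Here we allow neither.

Write $e\sim e'$ if $\partial g(e,e')<0$ for some section $g$. This relation on edges is symmetric, and is preserved when both edges are reversed.

\begin{claim}\label{clm:twist}
If $S$ is not balanced, there are edges $e_0\sim e_1\sim\dots\sim e_m=\bar e_0$.
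\end{claim}
\begin{proof}
Otherwise reversal pairs up the connected components of $\sim$, and we take one component from each pair as the arcs. If two arcs had $\partial g(e,e')>0$, then $e\sim\bar e'$, and $\bar e'$ would also be an arc.
\end{proof}

\begin{proposition}\label{prop:hard}
If $S$ is exposed and not balanced, then $\LS^*(S)$ is PLS-hard.
\end{proposition}
\begin{proof}
Extend the sequence in Claim~\ref{clm:twist} to $\mathbb{Z}_{2m}$ by $e_{j+m}=\bar e_j$. We simulate a ring instance of order $m$. A spin of phase $j$ becomes a variable whose values $a,b$ stand for $0,1$, where $e_j=(a,b)$. Its negation is the same variable read along $e_{j+m}$.

The functions exposing $a$ and $b$ supply fields of either sign. A section $g$ witnessing $e_j\sim e_{j+1}$ restricts to $\frac12|\partial g(e_j,e_{j+1})|\cdot[x\ne y]$ plus fields, which we cancel. This supplies the bonds. Finally, add to each variable a multiple of the function witnessing its edge, large enough that every best response lies in that edge. Local optima of the resulting instance are local optima of the ring instance, and Theorem~\ref{thm:ring} applies.
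\end{proof}

Our goal is now to show that balanced sets are LP-solvable. We may assume $|S|\ge2$. The first step is the familiar parametric path of linear programming \cite{GS}.

\begin{claim}\label{clm:walk}
Let $\ell,\ell'\in U$ have unique minimizers $a,a'$. There is a path of edges from $a$ to $a'$ along which $\ell'-\ell$ strictly decreases.
\end{claim}
\begin{proof}
Since $S$ is exposed, none of the evaluation maps $w\mapsto w(x)$ on $W$ is a convex combination of others. So the members of $W$ that agree on three given points form a subspace of codimension two. Add the same small generic member of $U$ to $\ell$ and $\ell'$. Their minimizers do not change, $\ell$ becomes injective, and the segment from $\ell$ to $\ell'$ avoids these subspaces. Along the segment, the minimizer changes only at functions with exactly two minimizers. Each change is to the one where $\ell'-\ell$ is smaller.
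\end{proof}

\begin{claim}\label{clm:height}
If $S$ is balanced, the arcs can be chosen so that some rational injective $p\in W$ increases along every arc.
\end{claim}
\begin{proof}
Let $p_0$ be the sum of $g(\cdot,a')-g(\cdot,b')$ over all sections $g$ and all arcs $(a',b')$. For an arc $e=(a,b)$ we have $p_0(b)-p_0(a)=-\sum_{g,e'}\partial g(e,e')\ge0$. Equality means that $e$ is related by $\sim$ to no edge, and such an arc may be reversed freely. Let $p$ be a small generic rational perturbation of $p_0$ in $W$, and direct these free edges so that $p$ increases.
\end{proof}

Reachability along arcs is therefore a partial order $\le$ on $S$. Summing along paths shows that $\partial g((a,b),(a',b'))\le0$ whenever $a<b$ and $a'<b'$. We isolate the properties of this situation that we need.

\begin{definition}
Let $P$ be a finite poset. A convex cone $K\subseteq\R^P$ is \emph{ordered} if
\begin{enumerate}
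\item[(O1)] it has nonempty interior;
\item[(O2)] every element of $P$ is the unique minimizer of some member of $K$;
\item[(O3)] whenever a member of $K$ has exactly two minimizers, they are comparable.
\end{enumerate}
Given ordered cones $K_i\subseteq\R^{P_i}$, a function $\Phi$ on $P_1\times\dots\times P_n$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] fixing all variables but the $i$th always gives a function in the interior of $K_i$;
\item[(R2)] fixing all variables but two always gives a function $g$ with $\partial g((a,b),(a',b'))\le0$ for all $a<b$ and $a'<b'$.
\end{enumerate}
\end{definition}

On a product of chains, (R2) is equivalent to submodularity \cite{Top78}.

\begin{claim}\label{clm:cone}
If $S$ is balanced, then $U$ is contained in an ordered cone on $(S,\le)$.
\end{claim}
\begin{proof}
Take $u_0$ in the relative interior of $U$, scaled so that $u_0-2p(a)p\in U$ for every $a\in S$. Put $\eta=\frac12\min_{a\ne b}(p(a)-p(b))^2$ and
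$$K=\{\ell+t(u_0-p^2+w):\ \ell\in U,\ t\ge0,\ w\in\R^S,\ \|w\|_\infty<\eta\}.$$
This convex cone satisfies (O1) and (O2). Members with $t=0$ satisfy (O3), since every edge joins comparable elements.

For the rest, scale to $t=1$ and let $a$ minimize $v=\ell+u_0-p^2+w$. The function
$$\ell_a=\ell+u_0-2p(a)p=v-w+(p-p(a))^2-p(a)^2$$
lies in $U$, and by the choice of $\eta$ its unique minimizer is $a$. Let $b$ be another minimizer of $v$, say with $p(a)<p(b)$. Then $\ell_b-\ell_a$ is a negative multiple of $p$. Claim~\ref{clm:walk} gives a path from $a$ to $b$ along which $p$ increases, so $a<b$.
\end{proof}

Write $M_i(\Phi)$ for the set of values that the $i$th variable takes in the global minimizers of $\Phi$. The next proposition turns the one-variable and two-variable conditions above into a global one. We prove it in Section~\ref{sub:cones}.

\begin{proposition}\label{prop:chain}
If $\Phi$ is regular, then every $M_i(\Phi)$ is a chain.
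\end{proposition}

\begin{theorem}\label{thm:struct}
If $S$ is exposed and balanced, then it is LP-solvable.
\end{theorem}
\begin{proof}
Suppose not. By the minimax theorem there are weights $w_{f,x,y}\ge0$ such that the function
$$\Phi(h)=\sum_{f,x,y}w_{f,x,y}\,f\big(h(x_1,y_1),\dots,h(x_r,y_r)\big)$$
exceeds $\sum w_{f,x,y}\frac12(f(x)+f(y))$ at every commutative $h$. By averaging we may assume $w_{f,x,y}=w_{f,y,x}$. The latter sum is then the value of $\Phi$ at the projection $h(a,b)=a$. Regard $\Phi$ as an instance with one variable $h(a,b)$ for each $(a,b)\in S^2$. It is invariant under transposing $h$, and none of its minimizers is commutative.

Take $u$ in the interior of the cone from Claim~\ref{clm:cone}, and add $\epsilon\sum_{a,b}u(h(a,b))$ to $\Phi$. For small $\epsilon>0$ this preserves both properties and makes $\Phi$ regular. By Proposition~\ref{prop:chain}, all minimizers lie in the product of chains $\prod_i M_i(\Phi)$. There $\Phi$ is submodular, so it has a greatest minimizer. The greatest minimizer is invariant under transposition, and so is commutative. This is a contradiction.
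\end{proof}

\subsection{Geometric Properties of Ordered Cones}\label{sub:cones}

We prove Proposition~\ref{prop:chain} by reducing it to posets with at most one incomparable pair.

\begin{claim}\label{clm:basic}
Let $K$ be an ordered cone.
\begin{enumerate}
\item The minimizers of any interior member of $K$ form a chain.
\item If $A$ is the set of minimizers of some $v\in K$, then the restrictions to $A$ of members of $K$ form an ordered cone. Interior members restrict to interior members.
\end{enumerate}
\end{claim}
\begin{proof}
For the first part, given two minimizers, raise all other values slightly and apply (O3). For the second, restriction is an open map and preserves (O2). If $\ell\in K$ has exactly two minimizers within $A$, these are the only minimizers of $\ell+Nv$ for large $N$, so they are comparable.
\end{proof}

The union of a nested family of ordered cones is ordered. By Zorn's lemma, every ordered cone is contained in a maximal one.

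\begin{claim}\label{clm:max}
A maximal ordered cone $K$ is defined by one inequality for each incomparable pair $\{a,b\}$, of the form
$$I_{ab}(\ell)=\theta\ell(a)+(1-\theta)\ell(b)-\sum_c\mu(c)\ell(c)\ \ge\ 0.$$
Here $0<\theta<1$ and $\mu$ is a probability distribution on $P\setminus\{a,b\}$, both depending on the pair. In particular, $K$ is polyhedral and contains all constant functions.
\end{claim}
\begin{proof}
The set $Z$ of functions minimized exactly on $\{a,b\}$ is convex and disjoint from $K$. Both sets are closed under positive scaling, so some nonzero linear functional $I$ is nonnegative on $K$ and nonpositive on $Z$. The set $Z$ is also closed under adding constants and raising values outside $\{a,b\}$. Hence the coefficients of $I$ sum to zero, and those outside $\{a,b\}$ are nonpositive.

These last coefficients cannot all vanish, since by (O2) the difference $\ell(a)-\ell(b)$ takes both signs on $K$. So $I<0$ on $Z$. Applying $I$ to a member of $K$ uniquely minimized at $b$ shows that the coefficient of $a$ is positive, and likewise for $b$. After scaling, $I$ has the stated form. The inequalities for all pairs define an ordered cone containing $K$, which equals $K$ by maximality.
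\end{proof}

\begin{claim}\label{clm:onepair}
Let $K$ be a maximal ordered cone. If the minimizers of every nonconstant member of $K$ form a chain, then $P$ has at most one incomparable pair.
\end{claim}
\begin{proof}
Different pairs give functionals with different sets of positive coefficients. So if there are two pairs, $K$ is neither a half-space nor the whole space. Choose an irredundant description $I_1,\dots,I_s\ge0$ of $K$ from Claim~\ref{clm:max}, where $s\ge2$. Replacing $I_1$ by $I_1+\epsilon I_2$ gives a strictly larger cone, for every $\epsilon>0$.

By maximality, the larger cone contains a function $\ell_\epsilon$ whose minimizers are exactly an incomparable pair. Since $|P|\ge3$, we may normalize $\ell_\epsilon$ to have minimum $0$ and maximum $1$. As $\epsilon\to0$, a subsequence with a fixed pair converges. The limit is a nonconstant member of $K$ with two incomparable minimizers, a contradiction.
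\end{proof}

The following lemma, proved below, is the base case. Posets with one incomparable pair also underlie the $1$-defect chains of \cite{JKT} and the skew bisubmodular functions of \cite{HKP}.

\begin{lemma}\label{lem:base}
Proposition~\ref{prop:chain} holds when every $K_i$ is maximal and every $P_i$ has at most one incomparable pair.
\end{lemma}

\begin{proofof}{Proposition~\ref{prop:chain}}
Take a counterexample $\Phi$ with $\sum_i|P_i|$ as small as possible. Enlarging the cones preserves regularity, so assume that each $K_i$ is maximal. Call a function \emph{bad} if one of its sets $M_i$ is not a chain. Let $\mathcal K$ be the cone of sums $\sum_i\ell_i(z_i)$ with $\ell_i\in K_i$. Fix $u=\sum_i u_i(z_i)$ with each $u_i$ interior to $K_i$, and put
$$\Lambda=\{\lambda\ge0:\ \Phi+\lambda u+\ell\text{ is bad for some }\ell\in\mathcal K\}.$$

This set contains $0$, and we claim that it has a maximum. For each pair of assignments $z,z'$ that are incomparable in some coordinate, the points $(\lambda,\ell)$ for which both are minimizers form a polyhedron. So $\Lambda$ is a finite union of projections of polyhedra, and is closed. If it were unbounded, one of these polyhedra would have a recession direction $(1,\ell)$ with $\ell\in\mathcal K$. Then $z$ and $z'$ would both minimize $u+\ell$. Some interior function $u_i+\ell_i$ would thus have incomparable minimizers, contrary to Claim~\ref{clm:basic}.

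Let $\Psi=\Phi+\lambda u+\ell$ be bad, with $\lambda=\max\Lambda$. It is regular. For $\epsilon\ge0$, define
$$\gamma_i^\epsilon(a)=\min\{(\Psi+\epsilon u)(z):\ z_i=a\}.$$
For $\epsilon>0$ and any $\ell_i'\in K_i$, the minimizers of $\gamma_i^\epsilon+\ell_i'$ form the set $M_i(\Psi+\epsilon u+\ell_i')$. This is a chain by the choice of $\lambda$. So $K_i+\R_{\ge0}\gamma_i^\epsilon$ is an ordered cone, and maximality gives $\gamma_i^\epsilon\in K_i$. Since $K_i$ is closed, $\gamma_i^0\in K_i$ as well.

Now $M_i(\Psi)$ is the set of minimizers of $\gamma_i^0$. By Claim~\ref{clm:basic}, the restriction of $\Psi$ to $\prod_iM_i(\Psi)$ is again a counterexample. Minimality forces $M_i(\Psi)=P_i$ for every $i$.

Suppose that some nonconstant member of $K_i$ had a set of minimizers $A$ that is not a chain. Restricting the $i$th variable of $\Psi$ to $A$ would give a regular function with $M_i=A$, a smaller counterexample. So Claim~\ref{clm:onepair} applies to every $K_i$, and Lemma~\ref{lem:base} says that $\Psi$ is not bad. This is a contradiction.
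\end{proofof}

\begin{proofof}{Lemma~\ref{lem:base}}
If $P_i$ is not a chain, let $\{a_i,b_i\}$ be its incomparable pair, with parameters $\theta_i,\mu_i$ from Claim~\ref{clm:max}. The other elements form a chain $C_i$. Each of them lies below both $a_i$ and $b_i$, or above both.

Suppose that $z,z'$ minimize $\Phi$, with $z_1=a_1$ and $z_1'=b_1$. Obtain $\Psi$ from $\Phi$ by subtracting $\epsilon$ whenever the first variable lies in $\{a_1,b_1\}$. For small $\epsilon>0$, $\Psi$ is still regular. We extend $\Psi$ to a convex function of one probability distribution $\xi_i$ on each $P_i$.

Identify elements with point masses. If $P_i$ is a chain, let $\pi_i$ be the identity. Otherwise put
$$\delta_i=\theta_ia_i+(1-\theta_i)b_i-\mu_i,\qquad
\pi_i\xi_i=\xi_i-\min\Big\{\frac{\xi_i(a_i)}{\theta_i},\frac{\xi_i(b_i)}{1-\theta_i}\Big\}\,\delta_i .$$
The distribution $\pi_i\xi_i$ is supported on a chain, so it has a quantile function $Q_i(t)$. Define
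$$G(\xi)=\int_0^1\Psi\big(Q_1(t),\dots,Q_n(t)\big)\,dt .$$
This function is continuous and piecewise linear. It agrees with $\Psi$ on point masses, and is constant in each direction $\delta_i$.

Let $H_i$ be the hyperplane on which the two terms in the minimum are equal. On each region cut out by these hyperplanes, the maps $\pi_i$ are linear and $G$ is their composition with the Lov\'asz extension of a submodular function on a product of chains. That extension is convex \cite{Lov,Bach}. To prove that $G$ is convex, it therefore suffices to check convexity across $H_i$ at a generic point $\xi$. At such a point all masses are positive, no other $H_j$ is met, and distinct quantile functions have no common jump.

Drop the index $i$ from $a,b,\theta,\mu,\delta,C$. Near $\xi$, the function $G$ is affine on each side of $H_i$. Let $D_a$ and $D_b$ be its one-sided derivatives in the directions $a-\mu$ and $b-\mu$. These directions point to opposite sides of $H_i$. Their combination with weights $\theta,1-\theta$ is $\delta$, along which $G$ is constant. So convexity across $H_i$ is equivalent to $\theta D_a+(1-\theta)D_b\ge0$.

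The distribution $\pi_i\xi_i$ has support $C$. Let $q$ be its mass below $a$, which is also its mass below $b$. Let $y$ be the vector of the other variables' quantiles at $q$, taken just inside $(0,1)$ if $q$ is an endpoint. We write $\Psi(c,y)$ with the $i$th variable first.

Consider moving a small mass from $c\in C$ to $a$. Suppose $c<a$, and let $c=c_0<\dots<c_s=a$ list the elements from $c$ to $a$. For each $j<s$, the quantile function changes from $c_j$ to $c_{j+1}$ on a short interval to the left of $q$. On that interval the other variables have values $y_j\le y$. By (R2), the derivative of $G$ is
$$\sum_{j<s}\big(\Psi(c_{j+1},y_j)-\Psi(c_j,y_j)\big)\ \ge\ \sum_{j<s}\big(\Psi(c_{j+1},y)-\Psi(c_j,y)\big)=\Psi(a,y)-\Psi(c,y).$$
If $c>a$, the steps go downward, on intervals where $y_j\ge y$, and (R2) gives the same bound. Averaging over $c$, and doing the same for $b$, we get
$$\theta D_a+(1-\theta)D_b\ \ge\ I_{ab}\big(\Psi(\cdot,y)\big)\ \ge\ 0$$
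by (R1). So $G$ is convex.

Finally, take $\xi_i=\theta_1z_i+(1-\theta_1)z_i'$ for every $i$. Convexity gives $G(\xi)\le\min\Phi-\epsilon$. But $\pi_1\xi_1=\mu_1$ avoids $a_1$ and $b_1$, so $G(\xi)$ is an average of values of $\Phi$. This is a contradiction.
\end{proofof}

\section{Hardness for Arbitrary Languages}\label{sec:all}

The previous section assumed that $S$ is exposed, that variables stay in $S$, and that constants are available. We now remove these assumptions.

\begin{lemma}\label{lem:expose}
Let $T$ be $k$-closed, and suppose $a\in T$ is not the unique minimizer of any member of $U(T)$. Then $T'=T\setminus\{a\}$ is $k$-closed, and $\LS^*(T')$ reduces to $\LS^*(T)$.
\end{lemma}
\begin{proof}
Singletons are exposed, so $T'$ is nonempty. A $T'$-instance with at most $k$ variables has a global minimizer with values in $T$. Any variable with value $a$ has another best response in $T$, so we can move these variables into $T'$ one at a time. Thus $T'$ is $k$-closed.

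For the reduction, take an integer-valued $T'$-instance and let its variables range over $T$. Suppose first that some $b\in T'$ has $u(a)=u(b)$ for all $u\in U(T)$. Changing a variable from $a$ to $b$ then never affects the objective. Replacing $a$ by $b$ throughout a local optimum over $T$ gives a local optimum over $T'$.

Otherwise, a generic one-variable $T$-instance $u$ has $u(a)\ne u(b)$ for all $b\in T'$. Scale it so that $\max u-\min u<1$ on $T$, and add it to every variable. A local optimum of the new instance is a local optimum of the old one. Moreover, $a$ never ties with another value in a variable's new cost. Since $a$ cannot be the unique best response, it is not used.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
Assume that no $k$-closed set is LP-solvable. By Lemma~\ref{lem:expose}, every $k$-closed set $T$ can be reduced to an exposed $k$-closed set. That set is unbalanced by Theorem~\ref{thm:struct}. So $\LS^*(T)$ is PLS-hard by Proposition~\ref{prop:hard}.

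Fix an instance of Local Max-Cut. For every nonempty $T\subseteq D$ we can build, in polynomial time, an integer-valued $T$-instance $J_T$ with the following property.
\begin{quote}
$(*)$ Any $k$-local optimum of $J_T$ over $D$ that has all its values in $T$ yields a locally optimal cut in polynomial time.
\end{quote}
If $T$ is $k$-closed, we use the reduction to $\LS^*(T)$. If not, we take a fixed instance with at most $k$ variables that has no global minimizer inside $T$. Its $k$-local optima are global, so $(*)$ holds vacuously.

We now build instances $\Phi_0,\dots,\Phi_{|D|}$ without constants, on variable sets $V_0\subseteq\dots\subseteq V_{|D|}$. The instance $\Phi_0$ has one variable and no terms. To form $\Phi_j$, consider every nonempty $T\subseteq D$ and every injective map $\sigma:T\to V_{j-1}$. For each, take a copy of $J_T$ on new variables, with each constant $a$ replaced by the variable $\sigma(a)$. Let $\Phi_j$ be the sum of these copies plus $N_j\Phi_{j-1}$, where the integer $N_j$ exceeds the total amount by which the copies can vary. Since $D$ is fixed, $\Phi_{|D|}$ has polynomial size.

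Let $z$ be a $k$-local optimum of $\Phi_{|D|}$. By the choice of the $N_j$, its restriction to each $V_j$ is a $k$-local optimum of $\Phi_j$. Let $T_j$ be the set of values that $z$ uses on $V_j$. These $|D|+1$ sets are nonempty and nested, so $T_{j-1}=T_j=T$ for some $j$. Choose $\sigma:T\to V_{j-1}$ with $z_{\sigma(a)}=a$ for every $a\in T$.

The copy of $J_T$ added for this $\sigma$ in round $j$ sees the correct constants. Its own variables occur in no other terms of $\Phi_j$, and their values lie in $T$. They therefore form a $k$-local optimum as in $(*)$, and we obtain a locally optimal cut.
\end{proofof}

\section{Discrete Preference Games}

In this last section we fix a finite rational metric space $(L,d)$ and consider the weighted games of \cite{LBNPD}. Player $i$ has a preferred strategy $s_i\in L$ and cost
$$c_i(z)=w_i\,d(s_i,z_i)+\sum_{j\ne i}w_{ij}\,d(z_i,z_j),$$
with nonnegative weights written in binary. The game is \emph{undirected} if $w_{ij}=w_{ji}$ for all $i,j$, and \emph{directed} if this is not required. Weights are essential to the complexity question. Without them, the potential of an undirected game on a fixed metric takes only polynomially many values.

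Let $\Gamma_d$ consist of $d$ and the functions $d(s,\cdot)$ for $s\in L$. The set $L$ is exposed. The equilibria of an undirected game are the $1$-local optima of its potential, which is an instance over $\Gamma_d$. Conversely, every $L$-instance can be written as a game, using the anchors of \cite{CKO}. For each $s\in L$, add a player who prefers $s$, with a weight exceeding the total weight of her links. By the triangle inequality she plays $s$ in every equilibrium, so links to her supply the terms $d(s,\cdot)$.

Write $[a,b]=\{x:d(a,x)+d(x,b)=d(a,b)\}$. The metric is \emph{modular} if every triple $a,b,c$ has a \emph{median}, meaning a point of $[a,b]\cap[b,c]\cap[a,c]$. Its \emph{support graph} joins distinct points $a,b$ when $[a,b]=\{a,b\}$. The metric is \emph{orientable} if this graph can be directed so that, in each $4$-cycle $a,b,b',a'$, we have $a\to b$ exactly when $a'\to b'$. Trees and products of paths are orientable modular. Three equidistant points are not, and neither is any cycle of length other than four.

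Hirai \cite{Hirai} showed that instances over $\Gamma_d$ can be minimized in polynomial time when $d$ is orientable modular. Dvo\v{r}\'ak and Kolmogorov \cite{DK} showed that the basic LP relaxation is then exact, so that $L$ is LP-solvable. The obstructions in the next proof are those of Karzanov \cite{Kar98,Kar04}.

\begin{lemma}\label{lem:metric}
$L$ is balanced for $\Gamma_d$ if and only if $d$ is orientable modular.
\end{lemma}
\begin{proof}
Suppose $d$ is orientable modular, and take a random $h$ satisfying (\ref{eq:fpol}). For an edge $(a,b)$, apply (\ref{eq:fpol}) to its witness, and then to $d(a,\cdot)$ and $d(b,\cdot)$. This shows that $h(a,b)$ equals each of $a,b$ with probability $1/2$. Let $e=(a,b)$ and $e'=(a',b')$ be edges with $\partial d(e,e')<0$. Let $\rho$ be the probability that $h(a,b)=a$ and $h(a',b')=b'$. Then
$$\mathbb{E}\,d\big(h(a,b),h(a',b')\big)=\tfrac12\big(d(a,a')+d(b,b')\big)-\rho\,\partial d(e,e'),$$
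so (\ref{eq:fpol}) forces $\rho=0$. Hence every $h$ in the support picks the first endpoints of both edges or the second endpoints of both. No edge can then be connected to its reverse by $\sim$, and $L$ is balanced by Claim~\ref{clm:twist}.

Conversely, suppose $L$ is balanced but not modular. Choose a triple $x_1,x_2,x_3$ with no median and with least perimeter. Its triangle inequalities are strict. Any two of its intervals meet only at their common endpoint. Indeed, replacing that endpoint by another common point gives a triple of smaller perimeter, whose median would be a median of $x_1,x_2,x_3$.

Let $v\in[x_1,x_2]\setminus\{x_1,x_2\}$. If $x_1\notin[v,x_3]$, then the triple $v,x_2,x_3$ has smaller perimeter. Its median lies in $[x_1,x_2]\cap[x_2,x_3]=\{x_2\}$, so $x_2\in[v,x_3]$. Thus $d(v,x_3)=d(v,x_j)+d(x_j,x_3)$ for $j=1$ or $j=2$. Put $\beta=(d(x_2,x_3)-d(x_1,x_3))/d(x_1,x_2)$, so that $|\beta|<1$. It follows that, for large $N$, the function
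$$N\big(d(x_1,\cdot)+d(x_2,\cdot)\big)+d(x_3,\cdot)-\beta\,d(x_1,\cdot)\ \in U$$
is minimized exactly on $\{x_1,x_2\}$. By symmetry all three pairs are edges. The strict triangle inequality gives $\partial d((x_1,x_2),(x_1,x_3))<0$, and similarly at the other corners. So at each corner the two arcs both enter or both leave, which is impossible in a triangle.

Hence $d$ is modular. Adjacent points $a,b$ of the support graph form an edge, witnessed by $d(a,\cdot)+d(b,\cdot)$. In a $4$-cycle $a,b,b',a'$, the median of $a,b,b'$ must be $b$, so $d(a,b')>d(b,b')$. Likewise $d(b,a')>d(a,a')$. Therefore $\partial d((a,b),(a',b'))<0$, and the arcs give the required orientation.
\end{proof}

The algorithm in the next theorem combines monotone best-response iteration, as in \cite{Top79,CKO,LBNPD}, with scaling. Scaling is needed because the order on $L$ may have neither a least nor a greatest element.

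\begin{theorem}
If $d$ is orientable modular, then every game on $(L,d)$, directed or not, has a pure Nash equilibrium, and one can be found in polynomial time. Otherwise, finding an equilibrium of an undirected game on $(L,d)$ is PLS-complete, and some directed game on $(L,d)$ has no pure equilibrium.
\end{theorem}
\begin{proof}
Suppose $d$ is not orientable modular. PLS-completeness follows from Lemma~\ref{lem:metric} and Proposition~\ref{prop:hard}. For the directed game, take the edges of Claim~\ref{clm:twist}; here $m\ge2$, since $\partial d(e,\bar e)>0$. Use anchors to represent spins $x_0,\dots,x_{m-1}$ on these edges, as in Proposition~\ref{prop:hard}. With one-way bonds, let $x_j$ strictly prefer to equal $x_{j-1}$ for $j\ge1$, and let $x_0$ strictly prefer to equal $\neg x_{m-1}$. No profile satisfies all of them.

Now suppose $d$ is orientable modular, and scale all costs to integers. Take the arcs and the function $p$ of Claim~\ref{clm:height}. For $v$ in the relative interior of $U$, define a map $B_v$ on profiles. Its $i$th coordinate $B_v(z)_i$ is the minimizer of $c_i(\cdot,z_{-i})+v$ with the largest value of $p$. Equivalently, it is the unique minimizer of $c_i(\cdot,z_{-i})+v-\epsilon p\in U$ for small $\epsilon>0$.

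If $z\le z'$, then $c_i(\cdot,z'_{-i})-c_i(\cdot,z_{-i})$ is nonincreasing along arcs, because $L$ is balanced. If $v'-v$ is also nonincreasing along arcs, the path of Claim~\ref{clm:walk} follows arcs forward, and so $B_v(z)\le B_{v'}(z')$. Consequently, whenever $v'-v$ is nonincreasing along all arcs or nondecreasing along all arcs, iterating $B_{v'}$ from a fixed point of $B_v$ gives a monotone sequence. With $n$ players, it reaches a fixed point of $B_{v'}$ within $n|L|$ steps.

Fix a rational $u$ in the relative interior of $U$ with a unique minimizer. Choose a rational $\delta>0$ such that $u+\delta p$ is also in the relative interior. Choose a rational $\theta\in(0,1)$ such that $(1-\theta)u+\delta p$ increases along arcs. These choices depend only on the metric. Both changes in the sequence
$$\lambda u\ \longrightarrow\ \lambda(u+\delta p)\ \longrightarrow\ \theta\lambda u$$
are of the kind just described. So a fixed point for $\lambda u$ yields one for $\theta\lambda u$ in polynomial time.

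Start with $\lambda$ of polynomial bit length, so large that all players choosing the minimizer of $u$ is a fixed point. After polynomially many rounds, $\lambda(\max u-\min u)<1$. Since the costs are integers, the fixed point is then a Nash equilibrium.
\end{proof}

\end{document}
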